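\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmks*}{Remarks}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\H{\mathcal{H}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{On the Heights of the Spectral Gaps of the Almost Mathieu Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The height of a spectral gap is the maximum of the Lyapunov exponent over the
gap, measured from its value on the spectrum. For the almost Mathieu operator
we prove an explicit inequality between the heights of gaps with consecutive
labels. It holds at every irrational frequency and every non-zero coupling,
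including the critical one. Its constant does not depend on the frequency, and
is asymptotically sharp at small and at large coupling. This gives a
frequency-independent lower bound for every height, and thus a quantitative
form of the Dry Ten Martini theorem.

Using the Remez inequality, we deduce a frequency-independent lower bound on
the total length of the gaps with large labels.
\end{abstract}

\section{Introduction}

The almost Mathieu operator acts on $\ell^2(\Z)$ by
\begin{equation}\label{eq:op}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+2\lambda\cos(\theta+2\pi n\alpha)\,\psi(n).
\end{equation}
Here $\lambda>0$ is the coupling, $\alpha$ is the frequency, and $\theta$ is
the phase. The coupling $\lambda=1$ is called critical. Let $N(E)$ be the
integrated density of states, averaged over $\theta$, and let
\begin{equation}\label{eq:thouless}
\gamma(E)=\int\ln|E-E'|\,dN(E')
\end{equation}
be the Lyapunov exponent.

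For irrational $\alpha$ the spectrum $\Sigma$ does not depend on $\theta$, and
$\gamma=\ln_+\lambda$ on $\Sigma$ (Bourgain and Jitomirskaya \cite{BJ}). By the
gap labelling theorem, every bounded component of $\R\setminus\Sigma$ is the
interior $G_k$ of one of the intervals
\[ \{E \mid N(E)\in k\alpha+\Z\},\qquad k\in\Z\setminus\{0\}. \]
The integer $k$ is the label of the gap. We study the \emph{heights}
\begin{equation}\label{eq:height}
h_k=h_k(\alpha,\lambda)
 =\sup\big\{\gamma(E)-\ln_+\lambda \;\big|\; N(E)\in k\alpha+\Z\big\}.
\end{equation}
Note that $h_0=+\infty$, and that $h_{-k}=h_k$ by the symmetry $E\mapsto-E$.
For irrational $\alpha$ and $k\neq0$, the number $h_k$ is the maximum in the
$k$-th gap of the Green function of the complement of $\Sigma$. It is positive
exactly when this gap is open. The heights are the lengths of the slits in the
Marchenko--Ostrovskii comb of $\Sigma$, and their sum is the Parreau--Widom sum
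(see \cite{ALSZ} for its behaviour in this model).

\vspace{2mm}

In 1982, Simon \cite{S}, following Kac, asked whether all the gaps $G_k$ are
open for every irrational $\alpha$ and every $\lambda$. This is the Dry Ten
Martini problem. Partial answers were given by Choi, Elliott and Yui
\cite{CEY}, by Puig \cite{P}, and by Avila and Jitomirskaya \cite{AJ1,AJ2}. In
2023, Avila, You and Zhou \cite{AYZ} settled the case $\lambda\neq1$.

In 2026, the critical case was settled by Borgnia and Faust \cite{BF}, and also
by Avila, You and Zhou (see the account in \cite{GJY}). Borgnia and Faust show
that the heights do not decrease as $\lambda$ grows towards $1$, so that a gap
which opens at small coupling stays open. An earlier approach through the
critical points of $\gamma$ is due to Riedel \cite{R}; see \cite{C} for its
history. Related models are treated in \cite{BFL,C}.

It remains to ask how small $h_k$ can be. Leguil, You, Zhao and Zhou
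\cite{LYZZ} proved exponential lower bounds on the gap lengths for
$\lambda\neq1$ and Diophantine $\alpha$, with constants depending on $\alpha$.
For $\lambda=1$, Krasovsky \cite{K} bounded the gaps near $E=0$ from below for
a special class of frequencies. The range of couplings in which perturbation
theory opens a given gap also depends on $\alpha$, through small divisors. We
are not aware of a published lower bound on all the heights which is uniform in
$\alpha$, for any value of $\lambda$.

We prove such a bound for every $\lambda$. Set
\begin{equation}\label{eq:kappa}
\lambda_*=\min(\lambda,\lambda^{-1}),\qquad
\kappa=\frac{\lambda_*}{\big(1+\sqrt{1+\lambda_*}\,\big)^2},
\end{equation}
and use the convention $\tanh(+\infty)=1$.

\begin{thm}\label{thm:main}
For every irrational $\alpha$ and every $\lambda>0$,
\begin{equation}\label{eq:ratio}
\tanh\frac{h_{k+1}}2\;\geq\;\kappa\,\tanh\frac{h_k}2,\qquad k=0,1,2,\dots
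\end{equation}
For every $\alpha\in\R$, rational or not,
\begin{equation}\label{eq:lower}
h_k\;\geq\;2\artanh\big(\kappa^k\big)\;>\;2\kappa^k,\qquad k=1,2,\dots
\end{equation}
The constant $\kappa$ is asymptotically sharp:
\begin{equation}\label{eq:sharp}
\lim_{\lambda_*\to0}\;\frac1\kappa\,\inf_{\alpha\notin\mathbb{Q}}
 \tanh\frac{h_1(\alpha,\lambda)}2=1.
\end{equation}
\end{thm}

\begin{rmks*}\hfill
\begin{enumerate}
\item The bound (\ref{eq:lower}) implies the Dry Ten Martini theorem. Our proof
does not use that theorem, or any other result on the existence of gaps. It
involves no small divisors, and it treats the critical coupling in the same way
as the others.
\item The length of an individual gap has no lower bound uniform in $\alpha$,
since $|G_k|\to0$ as $\alpha\to0$ for each fixed $k$. By (\ref{eq:lower}), the
height stays bounded away from zero while the gap shrinks.
\item Sharpness is claimed only in the sense of (\ref{eq:sharp}). For a fixed
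coupling we do not determine the best rate in $k$, and at $\lambda=1$ we do not
expect it to be exponential.
\end{enumerate}
\end{rmks*}

For example, at $\lambda=1$ we have $\kappa=3-2\sqrt2$, so that
$h_1\geq\frac12\ln2$ and $h_k>2\cdot6^{-k}$ at every frequency. If moreover
$\alpha=p/q$ in lowest terms, Chambers' formula (see, e.g., \cite{JKK}) gives
\[ q\,\gamma(E)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}
 \ln|\Delta(E)-2\cos x-2\cos y|\,dx\,dy\leq\ln\big(|\Delta(E)|+4\big), \]
where $\Delta$ is the discriminant. Hence, for $1\leq k<q$, the maximum of
$|\Delta|$ on the set $\{N\in kp/q+\Z\}$ is at least $\exp(2q\kappa^k)-4$,
whatever the numerator $p$ is.

\vspace{2mm}\noindent
Although a single gap may be arbitrarily short, the gaps with large labels
cannot all be short together.

\begin{thm}\label{thm:length}
For every irrational $\alpha$, every $\lambda>0$ and every $k\geq1$,
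\[ \sum_{|j|\geq k}|G_j|\;\geq\;64\,\max(1,\lambda)\,
   \Big(\frac\kappa8\Big)^{2k}. \]
\end{thm}

To prove Theorem~\ref{thm:main} we follow the maximum of the Lyapunov exponent
in a gap along a deformation, as in \cite{R,BF}. Our deformation keeps the
coupling fixed and changes the label. It passes through cocycles which are not
of Schr\"odinger form. Let
\[ R_t=\begin{pmatrix}\cos t&-\sin t\\ \sin t&\cos t\end{pmatrix},\qquad
   D_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}, \]
and for $a,b>0$ and $\phi\in\R$ set
\begin{equation}\label{eq:family}
A_{a,b,\phi}(\theta)=D_a\,R_{(\phi+\theta)/2}\,D_b\,R_{(\phi-\theta)/2}.
\end{equation}
Let $L=L(a,b,\phi)$ be the Lyapunov exponent of this cocycle over the rotation
$\theta\mapsto\theta+2\pi\alpha$ (the definitions are recalled in
Section~\ref{s:prel}). Our main tool is a differential inequality.

\begin{thm}\label{thm:diff}
Let $\alpha$ be irrational. If $A_{a,b,\phi}$ is uniformly hyperbolic and
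$\partial L/\partial\phi=0$, then
\begin{equation}\label{eq:diff}
\Big|\tanh a\,\frac{\partial L}{\partial a}
    -\tanh b\,\frac{\partial L}{\partial b}\Big|\leq\frac{\sinh L}{\cosh a}.
\end{equation}
\end{thm}

Products of the form (\ref{eq:family}) occur as transfer matrices of the
Chalker--Coddington network \cite{CC} with uniform flux. Similar first order
trigonometric cocycles appear in the work of Buslaev and Fedotov \cite{BuF} on
Harper's equation. The proof of Theorem~\ref{thm:diff} separates the positive
and negative frequencies of an invariant matrix function, as is done in the
construction of Lax equations \cite{RS}. Its last step applies Jensen's
inequality to decaying solutions, in the manner of Deift and Simon \cite{DS}.

\section{Preliminaries}\label{s:prel}

From now on $\alpha$ is irrational unless stated otherwise, and
$\omega=2\pi\alpha$. We write $[f]$ for the mean of a $2\pi$-periodic function
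$f$.

\subsection{Transfer matrices}

A cocycle is a real-analytic map $A:\R/2\pi\Z\to\SL(2,\R)$. Its transfer
matrices and its Lyapunov exponent are
\[ \Phi_n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta),\qquad
   L(A)=\inf_{n\geq1}\frac1n\big[\ln\|\Phi_n\|\big]. \]
The function $L$ is non-negative, and upper semicontinuous in the uniform norm.

The cocycle is \emph{uniformly hyperbolic} if it has two continuous invariant
line fields, $\ell^u(\theta)$ and $\ell^s(\theta)$, on which vectors decay
exponentially, uniformly in $\theta$, under backward and forward iteration
respectively. We say that it has \emph{degree} $k$ if $\ell^u(\theta)$ turns
through the angle $k\pi$ as $\theta$ goes from $0$ to $2\pi$.

We use the following standard facts (see, e.g., \cite{A,DF}). Uniform
hyperbolicity is an open condition. Where it holds, $L$ is positive and
continuous, and the degree is locally constant. The two line fields are
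analytic in $\theta$, and in any parameter on which $A$ depends analytically.

For traceless real $2\times2$ matrices put
$\langle X,Y\rangle=\frac12\tr XY$. This indefinite form is invariant under
$\Ad M:X\mapsto MXM^{-1}$. Given a uniformly hyperbolic $A$, let $X(\theta)$ be
the matrix which acts as $+1$ on $\ell^u(\theta)$ and as $-1$ on
$\ell^s(\theta)$. Then
\begin{equation}\label{eq:X}
\langle X,X\rangle=1,\qquad X(\theta+\omega)=\Ad A(\theta)\,X(\theta).
\end{equation}
If $A$ depends analytically on a parameter $t$, and $Z=(\partial_tA)A^{-1}$,
then
\begin{equation}\label{eq:deriv}
\partial_tL=\big[\langle X(\cdot+\omega),Z\rangle\big].
\end{equation}
Indeed, in a frame along $\ell^u$ and $\ell^s$ the cocycle is diagonal. To
first order, a perturbation changes the logarithm of the multiplier on the
unstable line by the upper left entry of $Z$ in this frame, and that entry is
$\langle X(\theta+\omega),Z(\theta)\rangle$.

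The operator (\ref{eq:op}) corresponds to the cocycle
\[ S_E(\theta)=\begin{pmatrix}E-2\lambda\cos\theta&-1\\1&0\end{pmatrix},
   \qquad L(S_E)=\gamma(E). \]
By Johnson's theorem \cite{J} (see \cite{DF} for the discrete case), $S_E$ is
uniformly hyperbolic if and only if $E\notin\Sigma$, and
\begin{equation}\label{eq:label}
N(E)\in-k\alpha+\Z\quad\text{if $S_E$ is uniformly hyperbolic of degree $k$.}
\end{equation}

Finally, Aubry duality \cite{AS} states that
$N_\lambda(E)=N_{1/\lambda}(E/\lambda)$. By (\ref{eq:thouless}),
$\gamma_\lambda(E)=\ln\lambda+\gamma_{1/\lambda}(E/\lambda)$. So the heights at
couplings $\lambda$ and $1/\lambda$ coincide, and the gaps differ by a dilation
by $\lambda$. We may therefore assume throughout that $\lambda\leq1$.

\subsection{Avila's theorem, and a corollary}

\begin{thm*}[Avila \cite{A}]
Let $A$ be a cocycle, and let $L(y)$ be the Lyapunov exponent of
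$\theta\mapsto A(\theta+iy)$. The function $L(y)$ is convex, and its right
derivative at $y=0$ is a non-negative integer. If this derivative vanishes and
$L(0)>0$, then $A$ is uniformly hyperbolic.
\end{thm*}

Let $\mathcal{A}$ be the set of cocycles of the form
$A(\theta)=C_{-}e^{-i\theta}+C_0+C_+e^{i\theta}$ for which the spectral radius
of $C_-$ is at most $1$. For $A\in\mathcal{A}$ and $k\in\Z$ define
\[ L_k(A)=\begin{cases}
 L(A),&\text{if $A$ is uniformly hyperbolic of degree $k$},\\
 0,&\text{otherwise.}\end{cases} \]

\begin{prop}\label{prop:uh}
If $A\in\mathcal{A}$ and $L(A)>0$, then $A$ is uniformly hyperbolic. Each $L_k$
is continuous on $\mathcal{A}$.
\end{prop}

\begin{proof}
As $y\to+\infty$, the matrices $e^{-y}A(\theta+iy)$ converge to
$C_-e^{-i\theta}$ uniformly in $\theta$. Hence
\[ \limsup_{y\to+\infty}\,(L(y)-y)\leq\inf_n\frac1n\ln\|C_-^n\|\leq0. \]
If the right derivative of $L(y)$ at $0$ were at least $1$, convexity would
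give $L(y)-y\geq L(0)>0$ for all $y>0$. So the derivative vanishes, and Avila's
theorem applies.

Continuity of $L_k$ at a uniformly hyperbolic cocycle is clear. At any other
point of $\mathcal{A}$ we have $L=0$. Continuity there follows from
$0\leq L_k\leq L$ and the upper semicontinuity of $L$.
\end{proof}

Since $\lambda\leq1$, we have $S_E\in\mathcal{A}$. Thus $\gamma=0$ on $\Sigma$,
and by (\ref{eq:label}) and the identity $h_{-k}=h_k$,
\begin{equation}\label{eq:hk}
h_k=\sup_{E\in\R}L_k(S_E),\qquad k\in\Z.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}

In this section we use Theorem~\ref{thm:diff}, which is proved independently in
Section~\ref{s:diff}. Let $\sigma_3=\mathrm{diag}(1,-1)$. Since
$\sigma_3R_t=R_{-t}\sigma_3$, we can rewrite (\ref{eq:family}) as
\begin{equation}\label{eq:family2}
A_{a,b,\phi}(\theta)=D_a\big(\cosh b\,R_\phi+\sinh b\,R_\theta\sigma_3\big).
\end{equation}
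The coefficient of $e^{-i\theta}$ is
$\frac12\sinh b\,D_a\left(\begin{smallmatrix}1&i\\ i&-1\end{smallmatrix}\right)$,
which has determinant $0$ and trace $\sinh a\sinh b$. Define $b=b(a)$ and $a_0$
by
\[ \sinh a\,\sinh b(a)=\lambda,\qquad \sinh a_0=\sqrt\lambda. \]
Then $A_{a,b(a),\phi}\in\mathcal{A}$ and $b(a_0)=a_0$. Also
\begin{equation}\label{eq:a0}
\tanh^2\frac{a_0}2=\Big(\frac{\sinh a_0}{1+\cosh a_0}\Big)^2=\kappa.
\end{equation}
For $a\geq a_0$ and $k\in\Z$ set
\[ H_k(a)=\max_{\phi}L_k\big(A_{a,b(a),\phi}\big). \]
These functions are continuous by Proposition~\ref{prop:uh}. The next three
lemmas describe them at $a=\infty$, at $a=a_0$, and in between.

\begin{lemma}\label{lem:infty}
$\lim_{a\to\infty}H_k(a)=h_k$ for every $k\in\Z$.
\end{lemma}

\begin{proof}
By (\ref{eq:family2}), $A_{a,b,\phi+\pi}(\theta+\pi)=-A_{a,b,\phi}(\theta)$, so
it suffices to take $\phi\in[0,\pi]$. Write $c=\cosh b(a)$ and $s=\sinh b(a)$,
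and use $E=e^ac\cos\phi$ as a parameter in place of $\phi$. Conjugation by
$D_{a/2}$ does not change $L_k$, and
\[ M_{a,E}(\theta):=D_{a/2}^{-1}A_{a,b(a),\phi}(\theta)D_{a/2}=
\begin{pmatrix}E+e^as\cos\theta&-c\sin\phi+s\sin\theta\\
c\sin\phi+s\sin\theta&e^{-a}(c\cos\phi-s\cos\theta)\end{pmatrix}. \]
As $a\to\infty$, we have $c\to1$ and $e^as\to2\lambda$. Hence
$M_{a,E}(\theta)\to S_E(\theta+\pi)$, uniformly in $\theta$ and in $E$ from a
bounded set. By Proposition~\ref{prop:uh}, $L_k(M_{a,E})\to L_k(S_E)$ uniformly
on bounded sets of $E$. Taking $E$ large, we see that $H_0(a)\to\infty=h_0$.

Now let $a$ be large and $|E|>10$. The upper left entry of $M_{a,E}$ has
modulus at least $7$, and the other entries have modulus at most $2$. The cone
$|x_2|\leq|x_1|$ is then mapped strictly into itself, so the cocycle is
uniformly hyperbolic of degree $0$. Thus for $k\neq0$ only $|E|\leq10$
contributes to $H_k(a)$. The same is true of the supremum in (\ref{eq:hk}), and
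the lemma follows.
\end{proof}

\begin{lemma}\label{lem:sym}
$H_k(a_0)=H_{1-k}(a_0)$ for every $k\in\Z$.
\end{lemma}

\begin{proof}
Let $C(\theta)=\sigma_3D_bR_{(\phi-\theta)/2}$, which is $2\pi$-periodic up to
sign. Then
\[\begin{split}
C(\theta+\omega)A_{a,b,\phi}(\theta)C(\theta)^{-1}
 &=\sigma_3D_bR_{(\phi-\theta-\omega)/2}D_aR_{(\phi+\theta)/2}\sigma_3\\
 &=D_bR_{(\theta+\omega-\phi)/2}D_aR_{-(\phi+\theta)/2}
  =A_{b,a,\frac\omega2-\phi}\big(\theta+\tfrac\omega2\big).
\end{split}\]
This conjugacy preserves the Lyapunov exponent and uniform hyperbolicity, and
sends $\ell^u(\theta)$ to $C(\theta)\ell^u(\theta)$. The rotation in $C$ lowers
the degree by one, $D_b$ preserves it, and $\sigma_3$ changes its sign.
Therefore
\[ L_k(A_{a,b,\phi})=L_{1-k}\big(A_{b,a,\frac\omega2-\phi}\big). \]
Take $a=b=a_0$ and maximise over $\phi$.
\end{proof}

\begin{lemma}\label{lem:mon}
On $[a_0,\infty)$, the function $\tanh\frac{H_k(a)}2\cdot\tanh\frac a2$ is
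non-decreasing, and the function $\tanh\frac{H_k(a)}2\big/\tanh\frac a2$ is
non-increasing.
\end{lemma}

\begin{proof}
Call these two functions $F$ and $G$. They are continuous, so it is enough to
show that at every $a>a_0$
\begin{equation}\label{eq:dini}
\liminf_{\epsilon\downarrow0}\frac{F(a+\epsilon)-F(a)}\epsilon\geq0,\qquad
\liminf_{\epsilon\downarrow0}\frac{G(a-\epsilon)-G(a)}\epsilon\geq0.
\end{equation}
If $H_k(a)=0$, this holds because $F,G\geq0$.

Suppose $H_k(a)>0$, and let the maximum be attained at $\phi$. The cocycle at
this point, and every nearby cocycle, is uniformly hyperbolic of degree $k$.
Hence $\partial L/\partial\phi=0$ at this point. Moreover, the analytic function
$f(x)=L(x,b(x),\phi)$ satisfies $f\leq H_k$ near $a$, with equality at $a$.
Since $b'(a)=-\tanh b/\tanh a$, Theorem~\ref{thm:diff} gives
$|f'(a)|\leq\sinh f(a)/\sinh a$. The derivative of $\ln\tanh\frac x2$ is
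$1/\sinh x$, so this says that at $x=a$
\[ \Big|\frac{d}{dx}\ln\tanh\frac{f(x)}2\Big|\leq\frac d{dx}\ln\tanh\frac x2. \]
Thus (\ref{eq:dini}) holds with $f$ in place of $H_k$. As $f$ touches $H_k$
from below, it also holds for $H_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\geq0$. We apply the first part of Lemma~\ref{lem:mon} to $H_{k+1}$ and
the second part to $H_{-k}$, between $a_0$ and $\infty$. Together with
Lemmas~\ref{lem:infty} and~\ref{lem:sym}, this gives
\[\begin{split}
\tanh\frac{h_{k+1}}2&\geq\tanh\frac{a_0}2\,\tanh\frac{H_{k+1}(a_0)}2\\
 &=\tanh\frac{a_0}2\,\tanh\frac{H_{-k}(a_0)}2
 \geq\tanh^2\frac{a_0}2\,\tanh\frac{h_{-k}}2.
\end{split}\]
By (\ref{eq:a0}), this is (\ref{eq:ratio}). Induction from $h_0=\infty$ gives
(\ref{eq:lower}) for irrational $\alpha$.

Next, let $\alpha$ be {\bf rational}, and take irrational $\alpha_n\to\alpha$.
This step works for every $\lambda>0$. Let $E_n$ be an energy at which the
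supremum defining $h_k(\alpha_n,\lambda)$ is attained. These energies are
bounded, so we may assume $E_n\to E$. The moments of $dN$ are continuous in the
frequency, and $N$ is a continuous function. Hence $N_{\alpha_n}\to N_\alpha$
uniformly, and $N_\alpha(E)\in k\alpha+\Z$. Since the logarithmic kernel in
(\ref{eq:thouless}) is upper semicontinuous,
$\gamma_\alpha(E)\geq\limsup\gamma_{\alpha_n}(E_n)$. This proves
(\ref{eq:lower}) at $\alpha$.

It remains to prove {\bf sharpness}. We show that for a fixed irrational
$\alpha\in(0,1)$
\begin{equation}\label{eq:h1}
h_1\leq\frac{\lambda}{2\sin\pi\alpha}+O(\lambda^2),\qquad\lambda\to0,
\end{equation}
where the implied constants depend on $\alpha$. Since
$\kappa=\lambda/4+O(\lambda^2)$ and $\alpha$ can be taken arbitrarily close to
$1/2$, the bounds (\ref{eq:h1}) and (\ref{eq:lower}) imply (\ref{eq:sharp}).

Let $N(E)=1-\alpha$. The potential $V_n=2\lambda\cos\theta_n$, where
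$\theta_n=\theta+n\omega$, has norm at most $2\lambda$. Comparison with the
free operator gives $|E-2\cos\pi\alpha|\leq2\lambda$, so $E=2\cos x$ with
$x=\pi\alpha+O(\lambda)$. For a non-zero real solution of $H\psi=E\psi$ write
$e^{ix}\psi(n)-\psi(n-1)=r_ne^{i\eta_n}$ with $r_n>0$. Then
\[ r_{n+1}e^{i\eta_{n+1}}=r_ne^{i(\eta_n+x)}
   \Big(1-\frac{V_n\sin\eta_n}{\sin x}\,e^{-i\eta_n}\Big). \]
Hence $\eta_{n+1}=\eta_n+\pi\alpha+O(\lambda)$ modulo $2\pi$, and
\[ \ln\frac{r_{n+1}}{r_n}=-\frac{\lambda}{2\sin x}
 \big(\sin(2\eta_n+\theta_n)+\sin(2\eta_n-\theta_n)\big)+O(\lambda^2). \]
The numbers $z_n=e^{i(2\eta_n+\theta_n)}$ satisfy
$(e^{4\pi i\alpha}-1)z_n=z_{n+1}-z_n+O(\lambda)$. So the averages of the first
sine over long intervals are $O(\lambda)$. Bounding the second sine by one, we
find that every solution grows at a rate at most
$\lambda/(2\sin\pi\alpha)+O(\lambda^2)$. Since $h_1=h_{-1}$, this is
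(\ref{eq:h1}).
\end{proof}

\section{Proof of Theorem~\ref{thm:length}}

We use the Remez inequality (see \cite[\S5.1]{BE}): if $I$ is a compact
interval, $K\subset I$ has positive measure, and $P$ is a real polynomial of
degree at most $n$, then
\begin{equation}\label{eq:remez}
\max_I|P|\leq T_n\Big(\frac{2|I|}{|K|}-1\Big)\sup_K|P|,
\end{equation}
where $T_n(\cosh t)=\cosh nt$ is the Chebyshev polynomial. We apply it to
transfer matrices through Egoroff's theorem, as Shamis and Sodin \cite{SS} did
with P\'olya's inequality. Recall that $\lambda\leq1$.

\begin{lemma}\label{lem:remez}
If $I$ is a compact interval and $E_*\in I\setminus\Sigma$, then
$|I\setminus\Sigma|\geq|I|\tanh^2\frac{\gamma(E_*)}2$.
\end{lemma}

\begin{proof}
We may assume $|\Sigma\cap I|>0$. Let $\Phi_n(E)$ be the transfer matrices of
$S_E$. By Kingman's and Fubini's theorems, we can fix $\theta$ so that
$\frac1n\ln\|\Phi_n(E)\|\to0$ for almost every $E\in\Sigma$. By Egoroff's
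theorem, the convergence is uniform on a set $K\subset\Sigma\cap I$ whose
measure is as close to $|\Sigma\cap I|$ as we wish. By uniform hyperbolicity,
$\frac1n\ln\|\Phi_n(E_*)\|\to\gamma(E_*)$.

The entries of $\Phi_n$ are polynomials in $E$ of degree at most $n$. Applying
(\ref{eq:remez}) to them and letting $n\to\infty$, we get
$\cosh\gamma(E_*)\leq2|I|/|K|-1$. Therefore
$|\Sigma\cap I|\leq|I|/\cosh^2\frac{\gamma(E_*)}2$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
The set $Q=\{j\alpha \mid |j|<k\}$ divides the circle $\R/\Z$ into $2k-1$ open
arcs. We claim that $k\alpha$ lies in an arc of maximal length.

Let $U$ be a longest arc. Then $U+\alpha$ contains no point of $Q$, except
possibly $(1-k)\alpha$. So either $-k\alpha\in U$, or $U+\alpha$ is again a
longest arc. The second alternative cannot repeat forever, since $\alpha$ is
irrational. Hence some longest arc contains $-k\alpha$, and the claim follows
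because $Q=-Q$.

Let $U\subset(0,1)$ now be the arc containing $k\alpha$, and let $I$ be the
closure of $N^{-1}(U)$. This is a subinterval of $[-4,4]$ which contains $G_k$.
It has $dN$-measure $\mu\geq1/(2k-1)$, and $I\setminus\Sigma$ is a union of
gaps $G_j$ with $|j|\geq k$. For $E\in I$, formula (\ref{eq:thouless}) gives
\[ 0\leq\gamma(E)\leq\mu\ln|I|+(1-\mu)\ln8, \]
and hence $|I|\geq8^{1-1/\mu}\geq8^{2-2k}$. Choose $E_*\in G_k$ with
$\gamma(E_*)=h_k$. By Lemma~\ref{lem:remez} and (\ref{eq:lower}),
\[ \sum_{|j|\geq k}|G_j|\geq|I\setminus\Sigma|\geq8^{2-2k}\kappa^{2k}.\qedhere \]
\end{proof}

\section{Proof of Theorem~\ref{thm:diff}}\label{s:diff}

Denote
\[ m_a=\frac{\partial L}{\partial a},\quad m_b=\frac{\partial L}{\partial b},
\quad t_a=\tanh a,\quad t_b=\tanh b,\quad \delta=t_am_a-t_bm_b. \]
From the Hilbert transform of the invariant matrix function $X$ we shall build
a matrix function $Y$ which is invariant up to constant terms proportional to
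$\delta$. We then estimate $[\langle Y,Y\rangle]$ in two ways.

Write a traceless real matrix as $x_0J+x_1\sigma_3+x_2\sigma_1$, where
\[ J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
   \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
   \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}, \]
and put $\zeta=x_1+ix_2$. In these coordinates the quadratic form
$\langle\cdot,\cdot\rangle$ is $-x_0^2+x_1^2+x_2^2$, and
\begin{align}
\Ad R_{t/2}&:\quad x_0\mapsto x_0,\qquad \zeta\mapsto e^{it}\zeta,\label{eq:adR}\\
\Ad D_t&:\quad x_1\mapsto x_1,\qquad x_2\mp x_0\mapsto e^{\pm2t}(x_2\mp x_0).
\label{eq:adD}
\end{align}
In particular,
\begin{equation}\label{eq:boost}
\Ad D_t\,(\sigma_1+\tanh t\;J)=\sigma_1-\tanh t\;J.
\end{equation}

Let $X_1=X$ be the matrix function (\ref{eq:X}) of $A_{a,b,\phi}$. We follow it
through the four factors of (\ref{eq:family}):
\[ X_2=\Ad R_{(\phi-\theta)/2}\,X_1,\qquad X_3=\Ad D_b\,X_2,\qquad
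   X_4=\Ad R_{(\phi+\theta)/2}\,X_3. \]
Then $X_1(\theta+\omega)=\Ad D_a\,X_4(\theta)$. All four functions are analytic
and $2\pi$-periodic, and $\langle X_j,X_j\rangle=1$.

\begin{lemma}\label{lem:means}
$[X_1]=[X_4]=m_a\sigma_3$ and $[X_2]=[X_3]=m_b\sigma_3$.
\end{lemma}

\begin{proof}
Formula (\ref{eq:deriv}) and the invariance of the form give
\[ m_a=\langle[X_1],\sigma_3\rangle,\qquad m_b=\langle[X_3],\sigma_3\rangle,
\qquad 0=2\frac{\partial L}{\partial\phi}
   =\langle[X_4],J\rangle+\langle[X_2],J\rangle. \]
The Lyapunov exponent of $A_{a,b,\phi}(\cdot+t)$ does not depend on $t$.
Applying (\ref{eq:deriv}) to this family, we get
$\langle[X_4],J\rangle-\langle[X_2],J\rangle=0$. So the coordinate $x_0$
vanishes for $[X_2]$ and $[X_4]$. By (\ref{eq:adR}), it also vanishes for
$[X_1]$ and $[X_3]$.

Now $[X_3]=\Ad D_b\,[X_2]$. By (\ref{eq:adD}), the coordinate $x_2$ of $[X_3]$
equals that of $[X_2]$ multiplied by $e^{2b}$, and also by $e^{-2b}$. Since
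$b>0$, both coordinates vanish. The coordinates $x_1$ of the two matrices are
equal. The same argument applies to $[X_1]=\Ad D_a\,[X_4]$.
\end{proof}

Let $\H$ be the Hilbert transform,
$\H e^{in\theta}=-i\,\mathrm{sign}(n)\,e^{in\theta}$, with $\H1=0$. It maps
real functions to real functions, and we apply it to matrices entrywise. Define
\begin{align*}
Y_1&=\H X_1+m_a(\sigma_1-t_aJ),& Y_2&=\H X_2-m_b(\sigma_1+t_bJ),\\
Y_3&=\H X_3-m_b(\sigma_1-t_bJ),& Y_4&=\H X_4+m_a(\sigma_1+t_aJ).
\end{align*}
These functions are analytic, and in particular bounded.

\begin{lemma}\label{lem:Y}
We have
\begin{align}
Y_3&=\Ad D_b\,Y_2,& Y_1(\theta+\omega)&=\Ad D_a\,Y_4(\theta),\label{eq:Y1}\\
Y_2&=\Ad R_{(\phi-\theta)/2}\,Y_1+\delta J,&
Y_4&=\Ad R_{(\phi+\theta)/2}\,Y_3+\delta J.\label{eq:Y2}
\end{align}
Moreover,
\begin{equation}\label{eq:parseval}
\big[\langle Y_3,Y_3\rangle\big]=1-t_b^2m_b^2\leq1.
\end{equation}
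\end{lemma}

\begin{proof}
The transform $\H$ commutes with translations and with constant linear maps.
Together with (\ref{eq:boost}), this gives (\ref{eq:Y1}).

For (\ref{eq:Y2}), put $\H_\pm f=\H f\pm i[f]$. The operator $\H_-$ multiplies
$e^{in\theta}$ by $-i$ if $n\geq0$, and by $i$ otherwise. The operator $\H_+$
multiplies it by $-i$ if $n\geq1$, and by $i$ otherwise. Therefore
\begin{equation}\label{eq:inter}
\H_+(e^{i\theta}f)=e^{i\theta}\H_-f,\qquad
\H_-(e^{-i\theta}f)=e^{-i\theta}\H_+f.
\end{equation}
Let $\zeta_j$ be the coordinate $\zeta$ of $X_j$. By (\ref{eq:adR}),
$\zeta_2=e^{i(\phi-\theta)}\zeta_1$ and $\zeta_4=e^{i(\phi+\theta)}\zeta_3$. By
Lemma~\ref{lem:means}, the coordinates $\zeta$ of $Y_1,Y_2,Y_3,Y_4$ are
\[ \H_+\zeta_1,\qquad \H_-\zeta_2,\qquad \H_-\zeta_3,\qquad \H_+\zeta_4. \]
So (\ref{eq:inter}) gives (\ref{eq:Y2}) in the coordinate $\zeta$. Next, $X_1$
and $X_2$ have the same coordinate $x_0$, and so do $X_3$ and $X_4$. Hence the
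coordinate $x_0$ increases by $t_am_a-t_bm_b=\delta$ from $Y_1$ to $Y_2$, and
also from $Y_3$ to $Y_4$. This proves (\ref{eq:Y2}).

Finally, $[(\H f)^2]=[f^2]-[f]^2$ for real $f$. Applying this to the three
coordinates of $X_3$, we obtain
\[ \big[\langle\H X_3,\H X_3\rangle\big]
 =\big[\langle X_3,X_3\rangle\big]-\langle[X_3],[X_3]\rangle=1-m_b^2. \]
Since $[\H X_3]=0$, the constant term of $Y_3$ adds $m_b^2(1-t_b^2)$ to this
mean. This proves (\ref{eq:parseval}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Fix $\theta$, and choose vectors in $\ell^u(\theta)$ and $\ell^s(\theta)$ with
determinant $1$. Propagate them forward and backward through the matrices
$A_{a,b,\phi}(\theta+n\omega)$, one factor at a time. Let $u_n$ and $v_n$ be
their values just before the factor $D_a$ of the $n$-th matrix. Then $u_n$
decays exponentially as $n\to-\infty$, and $v_n$ does so as $n\to+\infty$. Let
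$u$ and $v$ be their values just after the factor $D_b$ of the $0$-th matrix.
Introduce the norm
\[ \|w\|_a^2=|w|^2+|D_aw|^2,\qquad w\in\R^2, \]
and put
\[ S_-=\sum_{n\leq-1}\|u_n\|_a^2,\qquad S_+=\sum_{n\geq0}\|v_n\|_a^2. \]
The product $S_-S_+$ does not depend on the choice of the two vectors, and it
is a continuous function of $\theta$.

Consider the quantity $\det(w,Yw)$, where $w$ is one of the propagated vectors
and $Y$ is the function $Y_j(\theta+n\omega)$ attached to the same position. It
is unchanged when $w$ and $Y$ are replaced by $Mw$ and $\Ad M\,Y$ with
$M\in\SL(2,\R)$. Also $\det(w,Jw)=|w|^2$. By Lemma~\ref{lem:Y}, this quantity
is preserved by the factors $D_a$ and $D_b$, and it increases by $\delta|w|^2$
at each rotation. The two rotations adjacent to a factor $D_a$ together
contribute $\delta\|w\|_a^2$, where $w$ is the value just before $D_a$. Since
the $Y_j$ are bounded, summing over the past and over the future gives
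\[ \det(u,Y_3u)=\delta S_-,\qquad \det(v,Y_3v)=-\delta S_+. \]
As $\det(u,v)=1$, the matrix of $Y_3(\theta)$ in the basis $u,v$ has the form
\[ \begin{pmatrix}c&\delta S_+\\ \delta S_-&-c\end{pmatrix},\qquad c\in\R. \]
Hence $\langle Y_3,Y_3\rangle=c^2+\delta^2S_-S_+$, and (\ref{eq:parseval})
yields
\begin{equation}\label{eq:key}
\delta^2\,[S_-S_+]\leq1.
\end{equation}

It remains to bound $[S_-S_+]$ from below. The quadratic form $\|\cdot\|_a^2$
has determinant $(1+e^{2a})(1+e^{-2a})=4\cosh^2a$, and $\det(u_0,v_0)=1$. By
Hadamard's inequality,
\[ \|u_0\|_a^2\,\|v_0\|_a^2\geq4\cosh^2a. \]
The logarithms of the ratios $\|u_{n+1}\|_a/\|u_n\|_a$ and
$\|v_{n+1}\|_a/\|v_n\|_a$ are continuous functions of $\theta+n\omega$. By the
ergodic theorem, their means are $L$ and $-L$. Jensen's inequality in the form
$[\ln\sum e^{f_n}]\geq\ln\sum e^{[f_n]}$ therefore gives
\[ \Big[\ln\frac{S_-}{\|u_0\|_a^2}\Big]\geq\ln\frac{e^{-2L}}{1-e^{-2L}},\qquad
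   \Big[\ln\frac{S_+}{\|v_0\|_a^2}\Big]\geq\ln\frac1{1-e^{-2L}}. \]
Combining the last three inequalities, we obtain
\[ [S_-S_+]\geq\exp\big[\ln (S_-S_+)\big]
 \geq\frac{4\cosh^2a\;e^{-2L}}{(1-e^{-2L})^2}=\frac{\cosh^2a}{\sinh^2L}. \]
Together with (\ref{eq:key}), this gives $|\delta|\leq\sinh L/\cosh a$, which
is (\ref{eq:diff}).
\end{proof}

\end{document}
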